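\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\def\ep{\varepsilon}
\def\O{\Omega}
\def\R{\mathbb{R}}
\def\MM{\mathbb{M}}
\def\LL{\mathcal{L}}
\def\div{\operatorname{div}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{corol}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[teo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The $p$-Laplace system in two dimensions]{$H^2$ regularity, unique continuation and the $C^{p'}$ conjecture for the $p$-Laplace system in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $p$-Laplace system in the plane, for every $1<p<\infty$ and any number of components. We prove that the critical points of a nonconstant $p$-harmonic map are isolated and of finite order, and that these maps belong to $H^2_{loc}$, and to $C^{2,\gamma}_{loc}$ if $p<2$. For $p>2$ and a bounded right hand side we obtain the optimal regularity $C^{1,1/(p-1)}_{loc}$. In convex domains, with zero boundary values and a right hand side in $L^2$, we show that $|Du|^{p-2}Du\in H^1$ for all $p>1$.
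\end{abstract}

\maketitle

\section{Introduction}

Let $\O\subset\R^2$ be a connected open set and let $1<p<\infty$. We are concerned with weak solutions $u:\O\to\R^N$ of the system
\begin{equation}\label{problema}
-\Delta_p u=f\quad\mbox{in }\O,
\end{equation}
where $\Delta_pu=\div(|Du|^{p-2}Du)$ and $|Du|$ is the Euclidean norm of the $N\times2$ matrix $Du$. When $f=0$ we call $u$ a $p$-harmonic map. A critical point of $u$ is a point where $Du=0$.

\medskip

In the scalar case $N=1$, Del Pezzo and Mart\'inez \cite{DM} proved global $H^2$ regularity in planar convex domains. They extended a result of Liu and Barrett \cite{LB} to Lipschitz variable exponents of arbitrary size, with $f$ vanishing where the exponent exceeds $2$. Their proof writes the equation in nondivergence form and applies the $H^2$ estimate for linear equations with measurable coefficients in two variables. The same structure makes the complex gradient of a $p$-harmonic function quasiregular, and it underlies the main results of the planar scalar theory:
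\begin{itemize}
\item Nonconstant $p$-harmonic functions have isolated critical points, so unique continuation holds \cite{BI,Ma}.
\item They are of class $C^{1,1/3}$ for all $p$, and of class $C^2$ if $p<2$ \cite{IM}.
\item If $p>2$ and $f$ is bounded, then $u\in C^{1,1/(p-1)}_{loc}$ \cite{ATU}.
\end{itemize}
The last statement is the planar case of the $C^{p'}$ conjecture. For recent progress on the scalar conjecture in higher dimensions, see \cite{LL,MWZ}.

\medskip

For systems, neither that linear estimate nor quasiregularity is available. The gradient is H\"older continuous with some small exponent \cite{Uh,To}, and $p$-harmonic maps are in $H^2_{loc}$ for $p<3$, see \cite{Mi}. In convex domains, Cianchi and Maz'ya proved that $f\in L^2$ implies $|Du|^{p-2}Du\in H^1$, for all $p>1$ if $N=1$ \cite{CM1} and for $p>3/2$ if $N\ge2$ \cite{CM2}. The latter range was enlarged to $p>4-2\sqrt2$ in \cite{BCDM}. These results hold in every dimension. As far as we know, unique continuation, the $C^{p'}$ conjecture and the second order estimates for all $p$ have remained open for systems even in the plane. The scalar results cannot all carry over: for $p>7$ there are planar $p$-harmonic maps that are not $C^{1,1/3}$ (see Section \ref{coments}).

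\medskip

We settle these three questions in the plane. In the following statements $N\ge1$ is arbitrary.

\begin{teo}\label{critico}
Let $1<p<\infty$ and let $u$ be a nonconstant $p$-harmonic map in $\O$. Then
\begin{enumerate}
\item the critical points of $u$ do not accumulate in $\O$;
\item for each $x_0\in\O$ there is $m>0$ such that $\max_{\partial B_\rho(x_0)}|Du|\ge\rho^m$ for all small $\rho$;
\item $|Du|^{\gamma-1}Du\in H^1_{loc}(\O)$ for every $\gamma>0$. In particular, $u\in H^2_{loc}(\O)$.
\end{enumerate}
\end{teo}

\begin{teo}\label{optimo}
Let $u\in W^{1,p}(B_1;\R^N)$ be a weak solution of \eqref{problema} in the unit disc.
\begin{enumerate}
\item If $p>2$ and $f\in L^\infty(B_1)$, then
\[
\|Du\|_{C^{0,\frac1{p-1}}(B_{1/2})}\le C(p,N)\Big(\|Du\|_{L^p(B_1)}+\|f\|_{L^\infty(B_1)}^{\frac1{p-1}}\Big).
\]
\item If $p>2$ and $f=0$, then $u\in C^{1,a}(B_{1/2})$ for some $a=a(p,N)>\frac1{p-1}$.
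\item If $1<p<2$ and $f=0$, then $u\in C^{2,\gamma}(B_{1/2})$ for some $\gamma=\gamma(p,N)>0$.
\end{enumerate}
\end{teo}

The exponent in (1) is optimal, since $\Delta_p|x|^{p'}$ is constant for $p'=p/(p-1)$.

\begin{teo}\label{convexo}
Let $\O\subset\R^2$ be bounded and convex, $1<p<\infty$ and $f\in L^2(\O;\R^N)$. Then the weak solution $u\in W^{1,p}_0(\O;\R^N)$ of \eqref{problema} satisfies $|Du|^{p-2}Du\in H^1(\O)$, and
\[
\big\|D(|Du|^{p-2}Du)\big\|_{L^2(\O)}\le C(p,N)\|f\|_{L^2(\O)}.
\]
\end{teo}

From Theorem \ref{critico} we deduce unique continuation.

\begin{corol}\label{cu}
Two $p$-harmonic maps in $\O$ that agree on a set of positive measure are equal. If $u$ is $p$-harmonic and $u-u(x_0)$ vanishes to infinite order at some $x_0\in\O$, then $u$ is constant.
\end{corol}

The second order estimates quoted above come from multiplying the vector field $\frac12\nabla|Du|^2-Du^T\Delta u$ by a function of $|Du|$ and taking the divergence. We split this field in two parts. One records the rotation of the principal directions of $Du$ in the domain, and the other their rotation in the target. We weight the first by a function of $|Du|^p$ and the second by the same function of $2|Du|^{p-2}|u_{x_1}\wedge u_{x_2}|$. The divergence is then coercive for every $p$, even for logarithmic weights. The quantity $|Du|^{p-2}\det Du$ was used by Iwaniec, Koski and Onninen \cite{IKO} to obtain a minimum principle when $N=2$. Our Liouville theorem ends with a version of the classical length--area argument for quasiregular maps, and the passage from it to Theorem \ref{optimo} is a compactness argument of the kind used in \cite{ATU}.

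\bigskip

\noindent{\bf Organization of the paper}. Section \ref{prel} lists the known results that we use. The basic differential inequality is obtained in Section \ref{nodeg}, and Theorem \ref{critico} is proved in Section \ref{pt1}. Section \ref{liou} contains the Liouville theorem, from which Theorem \ref{optimo} follows in Section \ref{pt2}. Convex domains are treated in Section \ref{convex}, and Section \ref{coments} discusses the scope of the results. Two elementary inequalities are left for Appendix \ref{ap}.

\section{Preliminaries}\label{prel}

Adding a zero component if necessary, we assume that $N\ge2$. We set
\[
k=\frac{p-2}{p}\in(-1,1),\qquad \alpha_p=\min\Big\{1,\frac1{p-1}\Big\},\qquad\mbox{so that}\quad p\,\alpha_p=\frac{2}{1+|k|}.
\]
For the following interior estimate we refer to \cite{Uh,To,DKS}.

\begin{teo}\label{uhl}
There are $\alpha_0\in(0,1)$ and $C$, depending on $p$ and $N$, such that every weak solution of \eqref{problema} in $B_1$ satisfies
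\[
\|Du\|_{C^{0,\alpha_0}(B_{1/2})}\le C\Big(\|Du\|_{L^p(B_1)}+\|f\|_{L^\infty(B_1)}^{1/(p-1)}\Big).
\]
\end{teo}

Its counterpart at the boundary is proved in \cite{CD,BCDS}.

\begin{teo}\label{borde}
If $\O$ is bounded and smooth, $f\in C^\infty(\overline\O)$ and $u\in W^{1,p}_0(\O;\R^N)$ solves \eqref{problema}, then $u\in C^{1,\alpha}(\overline\O)$ for some $\alpha>0$.
\end{teo}

\begin{remark}\label{suave}
Near a point where $Du\ne0$, the difference quotients of $u$ solve linear strongly elliptic systems with H\"older coefficients. The $L^q$ and Schauder estimates for such systems \cite{GM} have the following standard consequences.
\begin{enumerate}
\item Suppose that $|Du|\le1$ and $|f|\le1$ in $B_1$, and that $|Du(0)|\ge\ep>0$. There is $r_0=r_0(p,N,\ep)>0$ such that $\|Du\|_{C^{0,b}(B_{r_0})}\le C(p,N,\ep,b)$ for every $b<1$. If $f=0$, the derivatives of every order satisfy similar bounds.
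\item In Theorem \ref{borde}, $u$ is smooth in $\{x\in\overline\O: Du(x)\neq0\}$.
\item A sequence of solutions with locally uniformly bounded gradients and $f_j\to0$ uniformly has, after subtracting constants, a subsequence converging in $C^1_{loc}$ to a $p$-harmonic map $U$. If $f_j=0$, the convergence is locally smooth in $\{DU\ne0\}$.
\end{enumerate}
Moreover, a $p$-harmonic map is real analytic away from its critical points \cite{Mo}.
\end{remark}

We identify $2$-forms in the plane with functions. To a $1$-form $\beta=\beta_1dx_1+\beta_2dx_2$ we associate the vector field $\beta^*=(\beta_2,-\beta_1)$. Thus $d\beta=\div\beta^*$ and $\int_{\partial B}\beta=\int_{\partial B}\beta^*\cdot\nu$, where $\nu$ is the outer normal.

\section{A differential inequality at non-degenerate points}\label{nodeg}

\subsection{Principal frames}
Let $\MM=\R^{N\times2}\setminus\{0\}$. For $P\in\MM$, with columns $P_1,P_2$, put $w=|P|$ and $L=\log w^p$. We write the singular value decomposition as
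\[
P=w\,(a_1\,v_1\otimes e_1+a_2\,v_2\otimes e_2),\qquad a_1=\cos\tfrac\psi2,\quad a_2=\sin\tfrac\psi2,\quad 0\le\psi\le\tfrac\pi2,
\]
where $e_1=(\cos\theta,\sin\theta)$, $e_2=(-\sin\theta,\cos\theta)$ and $v_1,v_2\in\R^N$ are orthonormal. Set
\[
s=\sin\psi=\frac{2|P_1\wedge P_2|}{w^2},\qquad c=\cos\psi,\qquad
M=\frac{2P^TP}{w^2}-I=c\,(e_1\otimes e_1-e_2\otimes e_2).
\]
The letter $c$ without a subscript always has this meaning. The functions $M$ and $s^2$ are smooth in $\MM$, and $s$ is locally Lipschitz. The form $d\theta$ is well defined, smooth and closed in $\{s<1\}$. In $\{0<s<1\}$ the frames are determined up to a common sign, so
\[
\omega=v_2\cdot dv_1
\]
is a well defined smooth form there. Both forms are invariant under rotations of $\R^2$. At a matrix with $\theta=0$ and $0<s<1$, differentiating the decomposition gives
\begin{equation}\label{dP}
\begin{aligned}
v_1\cdot dP_1&=d(wa_1),&\qquad v_2\cdot dP_1&=w(a_1\omega-a_2\,d\theta),\\
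v_2\cdot dP_2&=d(wa_2),& v_1\cdot dP_2&=w(a_1\,d\theta-a_2\omega),
\end{aligned}
\end{equation}
and hence
\begin{equation}\label{omth}
cw\,\omega=a_1v_2\cdot dP_1+a_2v_1\cdot dP_2,\qquad cw\,d\theta=a_2v_2\cdot dP_1+a_1v_1\cdot dP_2 .
\end{equation}

We also use two forms that are smooth in all of $\MM$ and invariant under dilations,
\[
\eta=\frac{P_2\cdot dP_1-P_1\cdot dP_2}{w^2},\qquad \zeta=c^2\eta+\tfrac12\,(M_{11}\,dM_{12}-M_{12}\,dM_{11}).
\]
By \eqref{dP}, and since $M_{11}=c\cos2\theta$ and $M_{12}=c\sin2\theta$,
\begin{equation}\label{etazeta}
\eta=s\,\omega-d\theta,\qquad \zeta=sc^2\omega\qquad\mbox{in }\{0<s<1\}.
\end{equation}
It follows from \eqref{omth} that $\zeta$ vanishes at the matrices with $s=0$ or $s=1$.

\medskip

Given a map $u$, we pull back all these objects by $Du$ and keep the same names. Their values and first derivatives at a point depend only on the \emph{jet} $(P,H)=(Du,D^2u)$. We write
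\[
h=\frac{|D^2u|}{w},\qquad \LL u=w^{2-p}\Delta_pu=\Delta u+(p-2)\,Du\,\nabla\log w,
\]
and we call a jet \emph{$p$-harmonic} if $\LL u=0$. From the definition, $\eta^*=\nabla\log w-w^{-2}Du^T\Delta u$. Therefore
\begin{equation}\label{eta}
2\eta^*=(I+kM)\nabla L-2w^{-2}Du^T\LL u,\qquad dL\wedge\eta\ge-C\,w^{-2}|\LL u|^2,
\end{equation}
where the inequality uses $I+kM\ge(1-|k|)I$.

\begin{remark}\label{jets}
For fixed $P$, the expression $\LL u$ is linear in $H$. If $u_{x_1x_1}=v$ and the other second derivatives vanish, then $\LL u=v+(p-2)w^{-2}(P_1\cdot v)P_1$. This is a symmetric map of $v$ with eigenvalues at least $\min\{1,p-1\}$. Hence every jet splits, continuously in $(P,H)$, as
\[
H=H_0+H_1,\qquad (P,H_0)\mbox{ $p$-harmonic},\qquad |H_1|\le C|\LL u|.
\]
In particular, every $p$-harmonic jet is a limit of $p$-harmonic jets with $0<s<1$. So it suffices to check on the latter any identity or inequality whose terms are continuous functions of the jet.
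\end{remark}

Define the vector fields
\[
Y=2\omega^*,\qquad Z=-2(d\theta)^*.
\]
We denote by $Y_j,Z_j,L_j,\psi_j$ the components of $Y,Z,\nabla L,\nabla\psi$ along $e_j$, and by $H^\perp$ the component of $D^2u$ orthogonal to the range of $Du$. Finally, $k_1=k$ and $k_2=-k$.

\begin{lema}\label{YZ}
On $p$-harmonic jets with $0<s<1$,
\begin{equation}\label{comp}
Y_j=\frac{\psi_j-k_js\,L_j}{c},\qquad Z_j=\frac{(c+k_j)L_j-s\,\psi_j}{c},
\end{equation}
\begin{equation}\label{divs}
\div Y=\frac{2|H^\perp|^2}{s\,w^2},\qquad \div Z=0,
\end{equation}
\begin{equation}\label{hess}
h^2\le C\big(|\nabla L|^2+|\nabla\psi|^2+w^{-2}|H^\perp|^2\big).
\end{equation}
\end{lema}

\begin{proof}
We may assume that $\theta=0$ at the point. Write $u_{ij}=u_{x_ix_j}$ and $\ell=\log w=L/p$. By \eqref{dP},
\[
v_1\cdot u_{1j}=w\big(a_1\ell_j-\tfrac12a_2\psi_j\big),\qquad v_2\cdot u_{2j}=w\big(a_2\ell_j+\tfrac12a_1\psi_j\big).
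\]
The equation says that $v_j\cdot\Delta u=-(p-2)wa_j\ell_j$ and $(\Delta u)^\perp=0$. Thus
\[
v_1\cdot u_{22}=w\big(-(p-1)a_1\ell_1+\tfrac12a_2\psi_1\big),\qquad v_2\cdot u_{11}=w\big(-(p-1)a_2\ell_2-\tfrac12a_1\psi_2\big).
\]
These formulas give \eqref{hess}. Substituting them in \eqref{omth}, we get
\begin{align*}
2c\,\omega&=-(\psi_2+ksL_2)\,dx_1+(\psi_1-ksL_1)\,dx_2,\\
2c\,d\theta&=\big((c-k)L_2-s\psi_2\big)\,dx_1-\big((c+k)L_1-s\psi_1\big)\,dx_2,
\end{align*}
which is \eqref{comp}.

Since $d\theta$ is closed, $\div Z=0$. Next, $d\omega=\partial_1v_2\cdot\partial_2v_1-\partial_2v_2\cdot\partial_1v_1$. The components of $dv_1$ and $dv_2$ in the range of $Du$ are $\omega v_2$ and $-\omega v_1$, which are orthogonal to each other. The remaining components are $(\partial_jv_i)^\perp=u_{ij}^\perp/(wa_i)$. As $u_{22}^\perp=-u_{11}^\perp$,
\[
d\omega=\frac{|u_{12}^\perp|^2-u_{11}^\perp\cdot u_{22}^\perp}{w^2a_1a_2}=\frac{|H^\perp|^2}{s\,w^2}.\qedhere
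\]
\end{proof}

\subsection{The inequality}
We call a smooth function $G$ on $[0,\infty)$ \emph{admissible} if $G(0)=0$, $G$ is linear near $0$, $G'$ is positive and nonincreasing, and $tG'(t)$ is nondecreasing. Such a function satisfies
\begin{equation}\label{G}
t^2|G''(t)|\le tG'(t)\le G(t).
\end{equation}
Given an admissible $G$ and $0\le\ep<1$, let $\sigma=(\ep^2+(1-\ep^2)s^2)^{1/2}$, so that $\max\{s,\ep\}\le\sigma\le1$. Define
\begin{equation}\label{beta}
\beta=\Psi\,\omega-\Phi\,d\theta,\qquad \Phi=G(w^p),\qquad \Psi=\frac s\sigma\,G(\sigma w^p),\qquad g=w^pG'(w^p).
\end{equation}

\begin{prop}\label{clave}
The form $\beta$ extends smoothly to $\MM$ and has the following properties.
\begin{enumerate}
\item $\beta=\Phi\eta$ where $s\in\{0,1\}$, and also in $\{w^p\le t_0\}$ if $G$ is linear on $[0,t_0]$.
\item On $p$-harmonic jets,
\[
|\beta|\le C\,\Phi h,\qquad d\beta\ge(c_0\,g-C\ep\Phi)\,h^2,
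\]
where $c_0,C>0$ do not depend on $G$ or $\ep$.
\item For each $\lambda\in(0,1]$ there are $\ep,c_1,C>0$, depending only on $p,N,\lambda$, such that if $\lambda G(t)\le tG'(t)$ for all $t$, then on all jets
\[
d\beta\ge g\,\big(c_1h^2-C\,w^{-2}|\LL u|^2\big).
\]
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{etazeta},
\begin{equation}\label{beta2}
\beta=\Phi\eta+(\Psi-s\Phi)\,\omega=\Phi\eta+\Theta\,\zeta,\qquad \Theta=\frac{\Psi/s-\Phi}{1-s^2}.
\end{equation}
Since $G$ is linear near $0$, the quotient $\Psi/s=G(\sigma w^p)/\sigma$ is a smooth function of $(w,s^2)$. It equals $\Phi$ when $s=1$. Hence $\Theta$ and $\beta$ are smooth in $\MM$, and (1) follows.

The concavity and monotonicity of $G$ give $s\Phi\le\Psi\le\Phi$, so $0\le\Psi-s\Phi\le c^2\Phi$. Together with \eqref{omth}, this proves that $|\beta|\le C\Phi h$.

To bound $d\beta$ we may assume that $0<s<1$. We have $d\Phi=g\,dL$ and $d\log s-d\log\sigma=\ep^2\sigma^{-2}d\log s$. Writing $t=\sigma w^p$, we find
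\[
d\Psi=g\,b\,(dL+d\log s)+e\,d\log s,
\]
where
\[
b=\frac{s\,G'(t)}{G'(w^p)},\qquad e=\frac{s\ep^2}{\sigma^3}\big(G(t)-tG'(t)\big).
\]
The two monotonicity conditions on $G'$ give $s\le b\le s/\sigma\le1$. Also, $0\le se\le\ep\Phi$. Since $d\log s=(c/s)\,d\psi$, Lemma \ref{YZ} yields
\begin{align*}
2\,d\beta&=\Psi\div Y+\nabla\Psi\cdot Y+\nabla\Phi\cdot Z\\
&=\frac{2\Psi}{s}\,\frac{|H^\perp|^2}{w^2}+g\sum_{j=1}^2q_{k_j}(L_j,\psi_j)+\frac es\sum_{j=1}^2\big(\psi_j^2-k_js\,L_j\psi_j\big),
\end{align*}
with
\begin{equation}\label{q}
q_\kappa(x,y)=\Big(1+\kappa\,\frac{1-sb}{c}\Big)x^2+\Big(\frac{b-s}{c}-\kappa b\Big)xy+\frac bs\,y^2 .
\end{equation}
In the first term, $\Psi/s\ge\Phi\ge g$. In the second, Lemma \ref{A1} gives $q_{k_j}(x,y)\ge\frac12(1-|k|)(x^2+y^2)$. The third is at least $-\frac14se|\nabla L|^2\ge-C\ep\Phi h^2$. Using \eqref{hess}, we obtain (2).

In (3) we have $\Phi\le g/\lambda$, so we can fix $\ep>0$ such that $d\beta\ge\frac12c_0gh^2$ on $p$-harmonic jets. Since $\sigma\ge\ep$, \eqref{G} shows that the derivatives of $\Psi/s$ with respect to $(L,s^2)$, up to order two, are bounded by $C\Phi$. The function $-\Theta$ is the average over $[s^2,1]$ of the derivative with respect to the second variable. Hence $|\Theta|+w|\nabla_P\Theta|\le C\Phi$. By \eqref{beta2}, $d\beta$ is then a quadratic form in $H$ of norm at most $Cg\,w^{-2}$. We conclude by splitting $H$ as in Remark \ref{jets} and using Young's inequality.
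\end{proof}

We will use the following admissible functions. Fix a smooth convex function $\mu$ with $\mu=1$ on $[0,\frac12]$ and $\mu(t)=t$ for $t\ge\frac32$. Then $\mu(t)$ and $t/\mu(t)$ are nondecreasing, and $\max\{1,t\}\le\mu(t)\le\frac32\max\{1,t\}$. For $0\le\lambda\le1$ and $\delta>0$, set
\begin{equation}\label{Gld}
G_{\lambda,\delta}(t)=\int_0^t\big(\delta\,\mu(\tau/\delta)\big)^{\lambda-1}d\tau .
\end{equation}
As $t^{1-\lambda}G'_{\lambda,\delta}$ is nondecreasing, $G_{\lambda,\delta}$ is admissible and $\lambda G_{\lambda,\delta}\le tG'_{\lambda,\delta}$. We also fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$.

\section{Proof of Theorem \ref{critico}}\label{pt1}

Throughout this section $u$ is a nonconstant $p$-harmonic map in $\O$, and $L=-\infty$ at its critical points. For $T\ge1$, let $\beta_T$ be the form \eqref{beta} with $\ep=0$, $G=G_{0,\delta}$ and $\delta=e^{-T}$. A disc $B\subset\subset\O$ is called \emph{regular} if $\partial B$ contains no critical point.

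\begin{lema}\label{cacc}
For every Lipschitz function $\varphi$ with compact support in $\O$,
\begin{equation}\label{log1}
\int_{\{L>-T\}}\varphi^2h^2\,dx\le C\int_\O|\nabla\varphi|^2\big(1+(L+T)_+\big)^2dx .
\end{equation}
For every regular disc $B$ there is a constant $C_B$, independent of $T$, such that
\begin{equation}\label{log2}
\int_{B\cap\{L>-T\}}h^2\,dx\le C\int_{\partial B}\beta_T\le C_B\,T .
\end{equation}
\end{lema}

\begin{proof}
Let $\Xi=\chi(w^p/\rho)$ with $0<\rho<\delta/4$. The form $\Xi\beta_T$ vanishes near the critical set, so it is smooth in $\O$. Where $d\Xi\neq0$ we have $\beta_T=\Phi\eta$, and hence $d\Xi\wedge\beta_T\ge0$ by \eqref{eta}. Proposition \ref{clave} now gives
\begin{equation}\label{aux}
d(\Xi\beta_T)\ge c_0\,\Xi\,g\,h^2,\qquad |\Xi\beta_T|\le C\,\Xi\,\Phi h .
\end{equation}
Multiplying by $\varphi^2$, integrating by parts and using Young's inequality, we get
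\[
\int\varphi^2\,\Xi\,g\,h^2\,dx\le C\int|\nabla\varphi|^2\,\Xi\,\frac{\Phi^2}{g}\,dx .
\]
Here $g\ge\frac23\min\{1,w^p/\delta\}$ and $\Phi\le\min\{w^p/\delta,\,1+(L+T)_+\}$, so \eqref{log1} follows. To prove \eqref{log2}, take $\rho$ so small that $\Xi=1$ on $\partial B$ and integrate \eqref{aux} over $B$.
\end{proof}

\begin{lema}\label{discos}
For every $x_0\in\O$ and almost every $r<\operatorname{dist}(x_0,\partial\O)$, the disc $B_r(x_0)$ is regular.
\end{lema}

\begin{proof}
Let $E=\{Du\ne0\}$. The functions $z_T=(1+L/T)_+$ are locally Lipschitz and converge pointwise to $\mathbf 1_E$ as $T\to\infty$. Since $|\nabla L|\le ph$, they are bounded in $H^1_{loc}(\O)$ by \eqref{log1}. Thus $\mathbf 1_E\in H^1_{loc}(\O)$, and so it is constant almost everywhere. As $E$ is open and nonempty, $|\O\setminus E|=0$.

By Fatou's lemma, for almost every $r$ there is a sequence $T_j\to\infty$ along which $z_{T_j}$ is bounded in $H^1(\partial B_r(x_0))$, hence equicontinuous on this circle. Then $\mathbf 1_E$ is continuous on the circle. Since almost every circle meets $E$, almost every circle is contained in $E$.
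\end{proof}

Suppose that $L\ge-T_0$ on $\partial B_r(x_0)$ and $L\le-T$ on $\partial B_\rho(x_0)$, where $\rho<r$ and $T>T_0$. Integrating the derivative of $\max\{L,-T\}$ along rays, we obtain
\begin{equation}\label{cap}
p^2\int_{B_r(x_0)\cap\{L>-T\}}h^2\,dx\ge\frac{2\pi(T-T_0)^2}{\log(r/\rho)} .
\end{equation}
If $x_0$ is a critical point, Theorem \ref{uhl} allows us to take $\log(1/\rho)=T/(p\alpha_0)+O(1)$. Therefore, for every regular disc $B$ centered at a critical point,
\begin{equation}\label{carga}
\liminf_{T\to\infty}\frac1T\int_{B\cap\{L>-T\}}h^2\,dx\ge\frac{2\pi\alpha_0}{p}.
\end{equation}

\begin{proof}[{\bf Proof of Theorem \ref{critico}}]
Let $B=B_r(x_0)$ be a regular disc. If it contains $n$ distinct critical points, Lemma \ref{discos} provides $n$ disjoint regular discs in $B$ centered at them. By \eqref{carga} and \eqref{log2}, $2\pi\alpha_0n\le pC_B$. This proves (1).

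For (2), let $T=-\max_{\partial B_\rho(x_0)}L$, which is finite by (1), and $T_0=-\min_{\partial B}L$. If $T\ge1+2|T_0|$, then \eqref{cap} and \eqref{log2} give $T\le C\log(r/\rho)$, with $C$ independent of $\rho$. In either case (2) follows.

For (3), split $B$ into $\{L>-1\}$ and the sets $\{-j-1<L\le-j\}$, $j\ge1$. By \eqref{log2},
\[
\int_Bw^{2\gamma}h^2\,dx\le C+C\sum_{j\ge1}(j+1)e^{-2\gamma j/p}<\infty .
\]
Thus $|Du|^{\gamma-1}Du$ is continuous in $B$, and outside a finite set it is smooth with square integrable gradient. Hence it belongs to $H^1(B)$.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{cu}}]
The difference of two $p$-harmonic maps is real analytic outside a locally finite set, whose complement in $\O$ is connected. This gives the first claim. The second follows from Theorem \ref{critico} (2), because Caccioppoli's inequality and Theorem \ref{uhl} give
\[
\sup_{B_\rho(x_0)}|Du|\le C\rho^{-1}\sup_{B_{4\rho}(x_0)}|u-u(x_0)|.\qedhere
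\]
\end{proof}

\section{A Liouville theorem}\label{liou}

\begin{teo}\label{liouville}
Let $p\ne2$ and let $u:\R^2\to\R^N$ be $p$-harmonic, with $|Du(x)|\le C(1+|x|)^{\alpha_p}$. Then $u$ is affine.
\end{teo}

We first attach a nonnegative measure to every $p$-harmonic map. It will show that a blow-down of $u$ takes values in a plane and has a positive winding number.

\subsection{Reduction to two components}
For a $p$-harmonic map we define, in the set $\{Du\neq0\}$,
\begin{equation}\label{X}
X=\nabla L+\frac{k}{1+s}\,M\nabla L+\nabla\log(1+s).
\end{equation}
Then $|X|\le Ch$ almost everywhere. By \eqref{comp}, where $0<s<1$ we have
\begin{equation}\label{XYZ}
X=Y+Z,\qquad Y=\frac{\nabla s-ks\,M\nabla L}{c^2},\qquad Z=\nabla L+\frac{kM\nabla L-\frac12\nabla s^2}{c^2}.
\end{equation}
By Remark \ref{jets}, the formula for $Z$ holds in all of $\{s<1\}$.

\begin{lema}\label{medida}
The distribution $\div X$ is a nonnegative measure in $\{Du\ne0\}$.
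\end{lema}

\begin{proof}
By Proposition \ref{clave}, the fields $X_T=2\beta_T^*/T$ are locally bounded in $\{Du\ne0\}$, uniformly in $T$, and satisfy $\div X_T\ge0$. It suffices to show that $X_T\to X$ almost everywhere.

For each $t>0$ we have $G_{0,e^{-T}}(t)/T\to1$. Hence $X_T=(\Psi Y+\Phi Z)/T\to X$ where $0<s<1$. Where $s\in\{0,1\}$, \eqref{eta} gives $X_T=2\Phi\eta^*/T\to(I+kM)\nabla L$. This equals $X$ almost everywhere on that set, because $\nabla s=0$ almost everywhere there, and $M=0$ when $s=1$.
\end{proof}

\begin{lema}\label{enteras}
Let $u$ be a nonconstant $p$-harmonic map in $\R^2$ whose gradient has polynomial growth. Then
\begin{enumerate}
\item all the critical points lie in some disc $B_{R_0}$;
\item there is $\Lambda$ such that the set $\mathcal G$ of those $t>\log R_0$ for which
\[
r\int_{\partial B_r}h^2\le\Lambda,\qquad r=e^t,
\]
has infinite Lebesgue measure;
\item the measure $\div X$ is finite in $\{|x|>R_0\}$.
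\end{enumerate}
\end{lema}

\begin{proof}
In \eqref{log1}, take $\varphi$ equal to $1$ in $B_{e^T}$, equal to $0$ outside $B_{e^{2T}}$, and affine in $\log|x|$ in between. Then $\int|\nabla\varphi|^2=2\pi/T$, and $L\le CT$ on the support of $\varphi$. Therefore
\begin{equation}\label{log3}
\int_{B_{e^T}\cap\{L>-T\}}h^2\,dx\le CT .
\end{equation}
By \eqref{carga} there are finitely many critical points, which gives (1).

Let $t_0=\log R_0$, and let $\bar L_T(t)$ be the mean of $L_T=\max\{L,-T\}$ over $\partial B_{e^t}$. By \eqref{log3} and the Cauchy--Schwarz inequality,
\[
|\bar L_T(t)-\bar L_T(t_0)|^2\le C(t-t_0)T\qquad\mbox{for }t_0\le t\le T.
\]
So there is $\tau\in(0,\frac12)$ such that $\bar L_T\ge-T/2$ on $[t_0,t_0+\tau T]$ for all large $T$. By \eqref{log3} and Chebyshev's inequality, there is $\Lambda$ independent of $T$ such that
\[
e^t\int_{\partial B_{e^t}\cap\{L>-T\}}h^2\le\Lambda
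\]
on at least half of this interval. On these circles the oscillation of $L_T$ is at most $p\sqrt{2\pi\Lambda}$, so for large $T$ they are contained in $\{L>-T\}$. Thus $|\mathcal G|\ge\tau T/2$ for all large $T$, which proves (2).

Finally, the flux $r\mapsto\int_{\partial B_r}X\cdot\nu$ agrees almost everywhere with a nondecreasing function, whose increments are the masses that $\div X$ gives to annuli. By (2) this function is bounded above, and (3) follows.
\end{proof}

\begin{lema}\label{plano}
If Theorem \ref{liouville} is false, there is a nonconstant $p$-harmonic map $U:\R^2\to\R^2$ with $DU(0)=0$ and $|DU(x)|\le C(1+|x|)^{\alpha_p}$, for which one of the following holds:
\begin{enumerate}
\item[(a)] $\det DU>0$ in $\{DU\ne0\}$;
\item[(b)] the second component of $U$ vanishes identically.
\end{enumerate}
Moreover, its field $X$ is smooth and divergence free in $\{DU\neq0\}$, and there is an integer $n\ge1$ such that
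\begin{equation}\label{grado}
\int_{\partial B_r}X\cdot\nu=4\pi n\qquad\mbox{for all large }r.
\end{equation}
\end{lema}

\begin{proof}
Let $u$ be a counterexample and $m(R)=\sup_{B_R}|Du|$. If $m$ were bounded, rescaling Theorem \ref{uhl} would show that $u$ is affine. So $m(R)\to\infty$. Choose $R_j\ge j$ with $m(R_j)R_j^{-\alpha_p}\ge\frac12\sup_{R\ge j}m(R)R^{-\alpha_p}$, and set
\[
u_j(x)=\frac{u(R_jx)-u(0)}{R_j\,m(R_j)} .
\]
A subsequence converges, as in Remark \ref{suave} (3), to a $p$-harmonic map $U$ with
\[
DU(0)=0,\qquad \sup_{B_1}|DU|=1,\qquad \sup_{B_R}|DU|\le2R^{\alpha_p}\quad(R\ge1).
\]
The set $E=\{DU\ne0\}$ omits the origin, and it is connected by Theorem \ref{critico}. By \eqref{X}, the fields associated with $u_j$ converge in the sense of distributions in $E$ to the field associated with $U$. Their divergences are dilations of the measure in Lemma \ref{enteras} (3), so their masses on compact subsets of $E$ tend to zero. From now on all quantities refer to $U$, and we have shown that
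\[
\div X=0\quad\mbox{in }E.
\]

In $\{s<1\}$ the field $Z$ is smooth and divergence free. By \eqref{X} and \eqref{XYZ}, the nonnegative, locally Lipschitz function $s$ is there a weak solution of the linear equation
\[
\div\big(c^{-2}\nabla s-s\,kc^{-2}M\nabla L\big)=\div(X-Z)=0,
\]
whose coefficients are locally bounded. By Harnack's inequality \cite[Theorem 8.20]{GT}, the set $\{s=0\}$ is open. Hence either $s>0$ in $E$ or $s\equiv0$ in $E$.

Suppose that $s>0$. The form $\omega-d\theta=\eta+\zeta/(s(1+s))$ is smooth in $\{s>0\}$, and $X=2(\omega-d\theta)^*$. By \eqref{divs} and Remark \ref{jets}, $H^\perp=0$ in $E$. Thus the range of $DU$ is a fixed plane, and after an orthogonal transformation of the target we are in case (a). Identifying that plane with $\mathbb C$, we have $v_2=iv_1$ and
\[
\partial_zU=\tfrac12w(a_1+a_2)\,v_1e^{-i\theta}\ne0 .
\]
Therefore $\omega-d\theta=d\arg\partial_zU$, and \eqref{grado} holds with some $n\in\mathbb Z$.

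Suppose that $s\equiv0$. Locally $DU=w\,v_1\otimes e_1$, and the component of $D^2U$ orthogonal to $v_1$ is $w\,Dv_1\otimes e_1$. Its symmetry gives $\partial_{e_2}v_1=0$. Its trace vanishes by the equation, which gives $\partial_{e_1}v_1=0$. So the range of $DU$ is a fixed line, and we are in case (b). Now $X=-2(d\theta)^*$, where $\theta$ is the argument of the gradient of the first component. Again \eqref{grado} holds with $n\in\mathbb Z$.

In both cases, the proof of Lemma \ref{medida} shows that $2\beta_T^*/T\to X$ boundedly at every point of a large circle. Since the origin is a critical point, \eqref{log2} and \eqref{carga} imply that $n>0$.
\end{proof}

\subsection{A lower bound for the growth}

\begin{proof}[{\bf Proof of Theorem \ref{liouville}}]
Suppose that the theorem is false. Let $U$ be given by Lemma \ref{plano}, and let $R_0$ and $\mathcal G$ be given by Lemma \ref{enteras} applied to $U$. In $\{DU\ne0\}$, define
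\[
F=L+\log(1+s),\qquad W=F\,X+\log\Big(\frac{2s}{1+s}\Big)\,Y .
\]
In case (b) we omit the last term, and we read $Y$ and $|\nabla s|^2/s$ as zero. In case (a), $Y=2\zeta^*/(sc^2)$ and $c^{-2}\log\frac{2s}{1+s}$ is a smooth function of $s\in(0,1]$. So $W$ is smooth in both cases. Let $e_*=e_2$ if $p>2$ and $e_*=e_1$ if $p<2$, and put
\[
\mathcal D=\frac{|\nabla s|^2}{s}+s|\nabla L|^2+c^2(e_*\cdot\nabla L)^2 .
\]

\emph{Step 1.} We claim that, for some $c_2>0$,
\begin{equation}\label{W}
\div W\ge\frac{|X|^2}{1+|k|}+c_2\mathcal D,\qquad |W-FX|^2\le C\,\mathcal D .
\end{equation}
In case (a) we may assume that $s<1$, by Remark \ref{jets}. As the target is two-dimensional, $\div X=\div Y=0$. With $z_0=c/(1+s)$, the components of $X$ are $X_j=(1+k_jz_0)L_j+z_0\psi_j$, and
\[
\div W=\sum_{j=1}^2\Big[(L_j+z_0\psi_j)X_j+\frac{\psi_j(\psi_j-k_jsL_j)}{s(1+s)}\Big].
\]
Since $|\nabla s|\le|\nabla\psi|$ and $e_*$ is the direction $e_j$ with $k_j<0$, the first inequality follows from Lemma \ref{A2}. The second follows from \eqref{XYZ}, because $c^{-2}|\log\frac{2s}{1+s}|\le Cs^{-1/2}$. In case (b) we have $X_j=(1+k_j)L_j$, and
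\[
\div W-\frac{|X|^2}{1+|k|}=\frac{2|k|(1-|k|)}{1+|k|}\,(e_*\cdot\nabla L)^2 .
\]
This proves the claim.

\emph{Step 2.} Set
\[
y(t)=\int_{R_0<|x|<e^t}\div W\,dx,\qquad A=\frac{8\pi n}{1+|k|}=4\pi n\,p\,\alpha_p .
\]
We claim that $\liminf_{t\to\infty}y'(t)>A$.

Otherwise $y'\le A+o(1)$ along a sequence $t\to\infty$. Rescale the corresponding circles to the unit circle $S$. By \eqref{grado} and \eqref{W},
\[
\frac{8\pi n^2}{1+|k|}+\frac1{1+|k|}\int_S|X-2n\nu|^2+c_2\int_S\mathcal D\le y'\le\frac{8\pi n}{1+|k|}+o(1).
\]
Hence $n=1$, $X\to2\nu$ in $L^2(S)$ and $\mathcal D\to0$ in $L^1(S)$.

By \eqref{X}, $s|X|^2\le C\mathcal D$, so $s\to0$ in $L^1(S)$. Since $|\nabla s|^2\le\mathcal D$, this convergence is uniform. It follows from \eqref{X} and \eqref{XYZ} that $X\cdot e_*\to0$ and $Y\to0$ in $L^2(S)$. Consequently,
\[
\nu\cdot e_*\to0\quad\mbox{and}\quad Z\to2\nu\qquad\mbox{in }L^2(S).
\]
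Let $\phi$ be the polar angle. As $Z\cdot\nu=-2\,d\theta/d\phi$, the second limit gives $\theta(\phi)-\phi=\theta(0)-2\phi+o(1)$ uniformly. But $|\nu\cdot e_*|$ equals $|\cos(\theta-\phi)|$ or $|\sin(\theta-\phi)|$, so $\int_S(\nu\cdot e_*)^2\to\pi$. This contradicts the first limit.

\emph{Step 3.} Let $t\in\mathcal G$ and $r=e^t$. The oscillation of $F$ on $\partial B_r$ and the integral $\int_{\partial B_r}|X|$ are bounded independently of $t$. The growth of $DU$ gives $F\le p\alpha_pt+C$ on this circle. Using \eqref{grado}, we get
\[
\int_{\partial B_r}F\,X\cdot\nu\le At+C .
\]
The divergence theorem and \eqref{W} then yield
\[
y(t)\le At+C+C\sqrt{y'(t)}\qquad\mbox{for }t\in\mathcal G .
\]
By Step 2, there is $A'>A$ such that $y(t)\ge A't$ for large $t$. Hence $y'\ge c_3y^2$ for all large $t\in\mathcal G$, with $c_3>0$. Since $y$ is nondecreasing, $y'/y^2$ is integrable at infinity. This is impossible, because $\mathcal G$ has infinite measure.
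\end{proof}

\section{Proof of Theorem \ref{optimo}}\label{pt2}

\begin{lema}\label{decae}
Let $p\ne2$. There is $\ep_0=\ep_0(p,N)\in(0,\frac12)$ with the following property. If $u$ solves \eqref{problema} in $B_1$ with $|Du|\le1$, $|f|\le\ep_0$ and $|Du(0)|\le\ep_0$, then
\[
\sup_{B_r}|Du|\le\tfrac12\,r^{\alpha_p}\qquad\mbox{for some }r\in[\ep_0,\tfrac12].
\]
\end{lema}

\begin{proof}
If not, Remark \ref{suave} (3) produces a $p$-harmonic map $u$ in $B_1$ with $Du(0)=0$, such that $m(r)=\sup_{B_r}|Du|$ satisfies $m(r)r^{-\alpha_p}\ge\frac12$ for all $r\le\frac12$. There are $r_j\to0$ and $C$ such that
\[
m(r)r^{-\alpha_p}\le C\,m(r_j)r_j^{-\alpha_p}\qquad\mbox{for }r_j\le r\le\tfrac12 .
\]
Indeed, if $m(r)r^{-\alpha_p}$ is bounded, any sequence will do. Otherwise, take for $r_j$ a maximum point of this function on $[1/j,1/2]$.

A subsequence of $(u(r_jx)-u(0))/(r_jm(r_j))$ converges to a $p$-harmonic map $U$ in $\R^2$ with $DU(0)=0$, $\sup_{B_1}|DU|=1$ and $|DU(x)|\le C(1+|x|)^{\alpha_p}$. This contradicts Theorem \ref{liouville}.
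\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{optimo}}]
Fix $a>\alpha_p$ such that $\ep_0^{a-\alpha_p}\ge\frac12$, with $a<1$ if $p>2$ and $a<2$ if $p<2$. Let $b=\alpha_p$ in (1), and $b=a$ in (2) and (3). The radius in Lemma \ref{decae} then satisfies $\sup_{B_r}|Du|\le r^b$.

By Theorem \ref{uhl}, translation and scaling, it is enough to obtain a uniform estimate at the origin under the assumption that $|Du|\le1$ and $|f|\le\ep_0$ in $B_1$. Suppose that $\sup_{B_\rho}|Du|\le\rho^b$, as is the case for $\rho=1$. The map
\[
u_\rho(x)=\rho^{-1-b}\big(u(\rho x)-u(0)\big)
\]
satisfies $|Du_\rho|\le1$ in $B_1$. Its right hand side is $\rho^{1-b(p-1)}f(\rho x)$, which is bounded by $\ep_0$ in all three cases. If $|Du(0)|\le\ep_0\rho^b$, Lemma \ref{decae} gives $\rho'\in[\ep_0\rho,\rho/2]$ with $\sup_{B_{\rho'}}|Du|\le(\rho')^b$, and we repeat the argument with $\rho'$.

If this process never stops, then $Du(0)=0$ and $|Du(x)|\le C|x|^b$ in $B_1$. Otherwise it stops at a radius $\rho$ for which $|Du_\rho(0)|>\ep_0$, and Remark \ref{suave} (1) applies to $u_\rho$. With $r_0$ as in that remark, the preceding steps give
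\begin{equation}\label{lejos}
\sup_{B_r}|Du|\le Cr^b\qquad\mbox{for }r_0\rho\le r\le1 .
\end{equation}

Let $p>2$, so that $b<1$. Using the remark in $B_{r_0\rho}$ and \eqref{lejos} outside, we obtain
\[
|Du(x)-Du(0)|\le C|x|^b\qquad\mbox{in }B_1 .
\]
This proves (1) and (2).

Let $p<2$ and $f=0$, so that $1<b<2$. The remark gives $|D^2u(0)|\le C\rho^{b-1}$, and $|D^3u|\le C\rho^{b-2}$ in $B_{r_0\rho}$. Together with \eqref{lejos}, this shows that
\[
|Du(x)-Du(0)-D^2u(0)x|\le C|x|^b\qquad\mbox{in }B_1 .
\]
When the process never stops, the same bound holds with $D^2u(0)=0$. Having such an expansion at every point, with a uniform constant, means that $Du\in C^{1,b-1}$. This proves (3).
\end{proof}

\section{The convex case}\label{convex}

In the plane $W^{1,p}_0(\O)\hookrightarrow L^2(\O)$ for every $p>1$, so the Dirichlet problem with $f\in L^2(\O;\R^N)$ has a unique weak solution.

\begin{proof}[{\bf Proof of Theorem \ref{convexo}}]
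Assume first that $\O$ is smooth and $f\in C^\infty(\overline\O)$. By Theorem \ref{borde} and Remark \ref{suave}, $Du$ is continuous in $\overline\O$ and smooth up to the boundary where it does not vanish.

Let $\lambda=\min\{1,2/p'\}$ and $G=G_{\lambda,\delta}$, and let $\beta$ be the form \eqref{beta} with $\ep$ as in Proposition \ref{clave} (3). For $0<\rho<\delta/4$, set
\[
\Xi=\chi(w^p/\rho)\,w^{(p-2)_+}.
\]
Then $\Xi\beta$ is smooth in $\overline\O$. Wherever $d\Xi\ne0$ we have $\beta=g\eta$. Indeed, $G$ is linear on $[0,2\rho]$ if $p<2$, and it is linear everywhere if $p\ge2$. As a function of $L$, the weight satisfies $0\le d\Xi/dL\le Cw^{(p-2)_+}$. Furthermore,
\[
g\,w^{(p-2)_+}\le w^{\lambda p+(p-2)_+}=w^{2p-2},\qquad w^{p-2}|\LL u|=|f|.
\]
Hence \eqref{eta} and Proposition \ref{clave} (3) give
\begin{equation}\label{global}
d(\Xi\beta)\ge c_1\,\Xi\,g\,h^2-C|f|^2\qquad\mbox{in }\O .
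\end{equation}

On $\partial\O$ we have $Du=\partial_\nu u\otimes\nu$, so $s=0$ wherever $Du\neq0$. At those points $\beta=\Phi\eta$. The restriction of $\eta$ to the boundary is $\nu_2\,d\nu_1-\nu_1\,d\nu_2=-\varkappa\,d\mathcal H^1$, where $\varkappa\ge0$ is the curvature. By Stokes' theorem,
\[
\int_\O d(\Xi\beta)=-\int_{\partial\O}\Xi\,\Phi\,\varkappa\,d\mathcal H^1\le0 .
\]
We integrate \eqref{global}, and let $\rho\to0$ and then $\delta\to0$. By Fatou's lemma,
\[
\int_{\{Du\ne0\}}|Du|^{2p-4}|D^2u|^2\,dx\le C\int_\O|f|^2\,dx .
\]
Let $V=|Du|^{p-2}Du$. The Lipschitz functions $(1-\tau/|V|)_+V$ converge uniformly to $V$ as $\tau\to0$, and the last inequality bounds their gradients in $L^2$. Thus $V\in H^1(\O)$ and $\|DV\|_{L^2(\O)}\le C\|f\|_{L^2(\O)}$, with $C$ independent of $\O$.

\medskip

In the general case, take smooth convex domains $\O_j$ increasing to $\O$, and $f_j\in C^\infty_0(\O;\R^N)$ converging to $f$ in $L^2$. Let $u_j\in W^{1,p}_0(\O_j;\R^N)$ be the corresponding solutions, extended by zero. They are bounded in $W^{1,p}_0(\O)$. Every test function in $\O$ is supported in $\O_j$ for large $j$, so any weak limit minimizes the energy associated with \eqref{problema} and equals $u$. Moreover,
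\[
\int_\O|Du_j|^p\,dx=\int_\O f_j\cdot u_j\,dx\to\int_\O f\cdot u\,dx=\int_\O|Du|^p\,dx ,
\]
so the convergence is strong. Hence $|Du_j|^{p-2}Du_j\to V$ in $L^{p'}(\O)$. The estimate for $DV$ passes to the limit on each compact subset of $\O$, and therefore holds in $\O$. Finally, $V\in L^2(\O)$ by Poincar\'e's inequality.
\end{proof}

\section{Comments}\label{coments}

The two different weights in \eqref{beta} are essential. The classical choice is $\beta=w^{\lambda p}\eta$. For it, Lemma \ref{YZ} gives, on $p$-harmonic jets,
\[
2w^{-\lambda p}\,d\beta=\frac{2|H^\perp|^2}{w^2}+\sum_{j=1}^2\big[\lambda(1+k_jc)L_j^2-k_js\,L_j\psi_j+\psi_j^2\big].
\]
If $p\ne2$ and $0<s<1$, this is indefinite for small $\lambda$. The mixed term is absent for scalar functions, which have $s=0$.

\medskip

In polar coordinates, the map $u=r^{1+a}(\cos2\phi,\sin2\phi)$ with $a>0$ is $p$-harmonic when
\[
(1+a)\big(1+(p-1)a\big)=4 .
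\]
Then $a<3/(p-1)$, and $a<1/3$ for $p>7$. So for $p>2$ and $N\ge2$, the best H\"older exponent for gradients of planar $p$-harmonic maps lies strictly between $1/(p-1)$ and $3/(p-1)$. In particular, Theorem \ref{optimo} (2) has the right order as $p\to\infty$. We have not determined the exact value of this exponent.

\medskip

Our arguments are restricted to two independent variables. Also, in contrast with the scalar results of \cite{DM}, Theorem \ref{convexo} is proved only for a constant exponent and zero boundary values. The latter are used to ensure that $Du$ has rank at most one on $\partial\O$.

\appendix

\section{Two quadratic forms}\label{ap}

In this appendix $0<s<1$ and $c=\sqrt{1-s^2}$.

\begin{lema}\label{A1}
If $s\le b\le1$ and $|\kappa|\le1$, the form \eqref{q} satisfies
\[
q_\kappa(x,y)\ge\tfrac12(1-|\kappa|)(x^2+y^2).
\]
\end{lema}

\begin{proof}
Since $q_\kappa$ is affine in $\kappa$, it suffices to consider $\kappa=0,1,-1$. Both $b$ and $(b-s)/c$ belong to $[0,1]$. Hence, for $\kappa=0$ and $\kappa=1$, the coefficients of $x^2$ and $y^2$ are at least $1$, while that of $xy$ lies in $[-1,1]$. This settles these two cases.

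For $\kappa=-1$, let $\tau=s/(1+c)=(1-c)/s$, so that $\tau<b$. Then
\[
q_{-1}(x,y)=\frac{s(b-\tau)}{c}\,x^2+\frac{(1+c)(b-\tau)}{c}\,xy+\frac bs\,y^2 .
\]
This form is nonnegative if $(1+c)^2(b-\tau)\le4bc$, that is, if $(1-c)^2b\le(1+c)s$. The last inequality holds because $1-c\le s$.
\end{proof}

\begin{lema}\label{A2}
Let $0<|\kappa|<1$, $z_0=c/(1+s)$, $\xi=(1+\kappa z_0)x+z_0y$ and
\[
Q(x,y)=(x+z_0y)\,\xi+\frac{y(y-\kappa sx)}{s(1+s)}-\frac{\xi^2}{1+|\kappa|}.
\]
There is $c_4>0$, depending only on $\kappa$, such that $Q\ge c_4(sx^2+y^2/s)$. If $\kappa<0$, then also $Q\ge c_4x^2$.
\end{lema}

\begin{proof}
Put $m=|\kappa|$ and $z=z_0\operatorname{sgn}\kappa\in(-1,1)$, and replace $y$ by $y\operatorname{sgn}\kappa$. Since $s=(1-z^2)/(1+z^2)$, the form becomes
\[
Q=\frac m{1+m}\big((1-z)x+zy\big)\big((1+mz)x+zy\big)-\frac{m(1+z^2)}2\,xy+\frac{y^2}{s(1+s)} .
\]
Dropping the term $mz^2y^2/(1+m)$, we get $Q\ge A_1x^2-2A_2xy+A_3y^2$, where
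\[
A_1=\frac{m(1-z)(1+mz)}{1+m},\qquad A_2=\frac{m(1-z)\,l}{4(1+m)},\qquad A_3=\frac1{s(1+s)}=\frac{(1+z^2)^2}{2(1-z^2)},
\]
and $l=1+m-(3-m)z$. Hence
\[
\frac{A_2^2}{A_1A_3}=\frac{m}{8(1+m)}\cdot\frac{1+z}{1+mz}\cdot\frac{(1-z)^2\,l^2}{(1+z^2)^2}.
\]
If $z\ge0$, then $|l|\le2$, and the last two factors are at most $2$ and $4$. If $z\le0$, then $|l|\le2(1-z)$ and $(1-z)^2\le2(1+z^2)$, so they are at most $1$ and $16$. In both cases
\[
\frac{A_2^2}{A_1A_3}\le\frac{2m}{1+m}<1 .
\]
Therefore $Q$ is bounded below by a positive multiple, depending only on $m$, of $(1-z)x^2+y^2/s$. Finally, $1-z\ge1-z_0\ge s/2$, and $1-z\ge1$ when $\kappa<0$.
\end{proof}

\end{document}
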